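\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{typearea}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bK}{\mathbb{K}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Fuk}{\mathrm{Fuk}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\RG}{\mathrm{R}\Gamma}
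\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\aMod}{\widehat{\mathrm{Mod}}}
\newcommand{\Cone}{\mathrm{Cone}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\musupp}{\mu\mathrm{supp}}
\newcommand{\id}{\mathrm{id}}

\title{An equivalence between the Fukaya category\\ of a cotangent bundle and Novikov sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compare Floer theory and microlocal sheaf theory over the Novikov ring. We prove that the Fukaya category of closed unobstructed Lagrangians in a cotangent bundle embeds almost fully faithfully into the equivariant Tamarkin category, as conjectured by Ike and Kuwagaki. No exactness or rationality is assumed. On complete almost modules, the embedding becomes an equivalence.
\end{abstract}

\section{Introduction}
\subsection{Main result}
Let $X$ be a closed connected oriented manifold of dimension $n\geq 1$. Three categories over the universal Novikov ring $\Lambda_0$ are attached to $T^*X$.
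\begin{enumerate}
\item The equivariant Tamarkin category $\mu^{\bR}(T^*X)$. It consists of the sheaves on $X\times\bR_t$ that are equivariant under translations in $t$, modulo those with non-positive microsupport \cite{Tam,IK}.
\item The category $\Sh(X,\cA)$ of Novikov sheaves. These are the sheaves on $X$ with values in the category $\cA$ of derived complete almost $\Lambda_0$-modules.
\item The Fukaya category. Its objects are possibly non-exact, possibly immersed Lagrangians with bounding cochains \cite{FOOO,AJ,Fuk}.
\end{enumerate}
Kuwagaki \cite{Kuw} proved that (1) and (2) are almost equivalent, and Kuwagaki--Zhang \cite{KZ} refined this to an equivalence. A principal motivation for \cite{Kuw} was the conjecture of Ike--Kuwagaki \cite[\S1.2]{IK} that (3) embeds almost fully faithfully into (1), each Lagrangian going to a sheaf quantization of itself. The embedding was expected to come from family Floer theory, which naturally takes values in (2).

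In this paper, we prove this conjecture for closed Lagrangians in $T^*X$. We also show that the Fukaya category recovers the whole Tamarkin category.

For a smooth function $f$ on $X$, let $\Gamma_f$ be the graph of $-df$ and let $S_f$ be its standard sheaf quantization. Take any countable family of closed graded relatively spin immersed Lagrangians in general position, and add to it a dense family of graphs. Let $\Fuk(T^*X)$ be the Fukaya category over $\Lambda_0$ formed by these Lagrangians with all their bounding cochains (Section~\ref{sec:basics}).

\begin{theorem}\label{thm:main}
There is a $\Lambda_0$-linear functor
\begin{equation}
\Phi\colon \Fuk(T^*X)\longrightarrow \Sh(X,\cA)\simeq \mu^{\bR}(T^*X)
\end{equation}
with the following properties.
\begin{enumerate}
\item For the graphs in the family, $\Phi(\Gamma_f)\cong S_f$ and $\Hom(S_f,\Phi(L))\cong CF(\Gamma_f,L)$ in $\cA$.
\item $\Phi(L)$ is a sheaf quantization of $L$: it satisfies $\musupp(\Phi(L))=L$, and it has microlocal rank one in the sense of Proposition~\ref{prop:musupp}.
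\item $\Phi$ is almost fully faithful.
\item $\Phi$ extends to an equivalence $\aMod(\Fuk(T^*X))\simeq\mu^{\bR}(T^*X)$, where $\aMod$ denotes the category of derived complete almost modules.
\end{enumerate}
\end{theorem}

We take the construction of the Fukaya category from \cite{Fuk}. The four standard properties of it that we use are listed in Section~\ref{sec:basics}, and the proof applies to any construction having them. The conjecture in \cite{IK} also covers non-compact Lagrangians and other Weinstein manifolds, and it includes a comparison of curved $A_\infty$-algebras. We do not treat these parts, nor do we compute the microlocal monodromy of $\Phi(L)$.

The proof never counts a non-constant holomorphic curve. Modulo a small power of $T$, the Floer complexes $CF(\Gamma_f,L)$ split into contributions of individual intersection points. This gives a Mayer--Vietoris property in $f$, and hence a sheaf $\Phi(L)$. Next, Poincar\'e duality shows that the part of $L$ invisible to the graphs is a direct summand of $L$. Over $\Lambda_0$, such a summand is detected at energy zero, where it must vanish.

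\begin{remark}
We describe the closest earlier work.
\begin{enumerate}
\item For exact Lagrangians and without the action filtration, the comparison is due to Nadler--Zaslow \cite{NZ} and Nadler \cite{Nad}. Viterbo \cite{Vit} constructed the sheaf quantization of a closed exact Lagrangian from Floer theory. The use of graphs as test objects goes back to Fukaya--Oh \cite{FO} and Kasturirangan--Oh \cite{KO}.
\item Kuwagaki--Petr--Shende \cite{KPS} proved the conjecture for \emph{rational} Lagrangians in Weinstein manifolds. They lift the Lagrangians to a prequantization bundle, which requires the periods to be discrete. Here the periods are arbitrary, and the method is different.
\item Approximate generation of closed exact Lagrangians by cotangent fibers was proved in \cite{ABC,GVZ}. Local approximation of sheaves with bounded microsupport by constant sheaves, as in Section~\ref{sec:finite}, appears in \cite{GVic,GVZ}.
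\item The splitting argument in Section~\ref{sec:proof} is modelled on automatic generation for Calabi--Yau categories \cite{Gan}.
\end{enumerate}
\end{remark}

\subsection{Why is the theorem important?}
\subsubsection{Sheaf quantization}
The category $\mu^{\bR}(T^*X)$ is used as a substitute for the Fukaya category over $\Lambda_0$, for instance in \cite{IK,KZ}. Theorem~\ref{thm:main} justifies this for cotangent bundles. Every bounding cochain yields a sheaf quantization, and sheaf theory computes Floer cohomology together with its torsion exponents.

\subsubsection{Topology of non-exact Lagrangians}
Let $\Lambda$ be the Novikov field. Inverting $T$ gives the following result. Its second part extends the theorem of Fukaya--Seidel--Smith \cite{FSS} and Nadler \cite{Nad} from exact to unobstructed Lagrangians.

\begin{corollary}\label{cor:field}
\begin{enumerate}
\item There is a fully faithful functor $L\mapsto E_L$ from $\Fuk(T^*X)\otimes\Lambda$ to the bounded derived category of sheaves of $\Lambda$-vector spaces on $X$ with locally constant cohomology of finite rank.
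\item Suppose that $X$ is simply connected. Then every object whose Lagrangian $L$ is connected and embedded is isomorphic over $\Lambda$ to a shift of a graph $\Gamma_f$. In particular, the Betti numbers satisfy $b_i(L)\geq b_i(X)$ for all $i$, and any two such Lagrangians intersect.
\end{enumerate}
\end{corollary}

The curvature of an embedded graded Lagrangian lies in its second cohomology. Hence (2) applies to every closed connected relatively spin Lagrangian submanifold with vanishing Maslov class and $b_2(L)=0$.

\subsection*{Notation}
The ground field $\bK$ is that of the Floer theory; in \cite{Fuk} it is $\bR$. We write $\fm$ for the maximal ideal of $\Lambda_0$ and $v$ for the valuation of $\Lambda$. We regard dg and $A_\infty$-categories as $\infty$-categories, and tensor products are derived. The symbol $M/T^a$ means the cone of $T^a\colon M\to M$. We fix a Riemannian metric on $X$, with distance $d$, and write $\pi\colon T^*X\to X$ for the projection.

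\section{Almost modules}
In this section, we fix the algebraic framework. We refer to \cite{Kuw,KZ} for background.

\subsection{Definition}
\begin{definition}
Let $M$ be a complex of $\Lambda_0$-modules, a complex of sheaves of $\Lambda_0$-modules on $X$, or a right module over a small $\Lambda_0$-linear category $\cD$. We call $M$ \emph{negligible} if $\fm\otimes M/T=0$, that is, if $\fm$ kills the cohomology of $M/T$. We denote the quotients of the three derived categories by the negligible objects by
\[
\cA,\qquad \Sh(X,\cA),\qquad \aMod(\cD).
\]
\end{definition}

These categories are presentable. Each quotient functor has a fully faithful right adjoint $M\mapsto M_*=\RHom(\fm,\widehat M)$, where $\widehat M$ is the derived $T$-adic completion. Thus $\cA$ is the category of derived complete almost modules. All three categories are enriched over $\cA$, and $\Hom$ will denote the enriched Hom. Tensor products, pullbacks and proper pushforwards of sheaves descend to the quotients. An object of $\Sh(X,\cA)$ is zero if all its stalks are zero.

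The representable modules $Y_c$ generate $\aMod(\cD)$ under shifts and colimits, and $\Hom(Y_c,M)=M(c)$. Perfect complexes are derived complete. Hence, if the morphism complexes of $\cD$ are perfect, the Yoneda functor $\cD\to\aMod(\cD)$ is \emph{almost fully faithful}: the maps it induces on morphism complexes have cones whose cohomology is killed by $\fm$.

\subsection{Small objects}
An object $M$ is \emph{$\delta$-small} if $T^\delta\id_M=0$. Two objects are \emph{$\delta$-isomorphic} if there are morphisms in both directions whose composites are both $T^\delta$. An extension of a $\delta$-small object by a $\delta'$-small object is $(\delta+\delta')$-small.

\begin{lemma}\label{lem:nakayama}
Let $M$ be an object of one of the three categories, and let $\varepsilon>0$. If $M/T^\varepsilon$ is $\delta$-small for every $\delta>0$, then $M=0$.
\end{lemma}
\begin{proof}
The ideal $\fm$ kills the cohomology of $M_*/T^\varepsilon$. So $T^\varepsilon$ is invertible on $\fm\otimes M_*$, and hence so is $T$. Thus $M_*$ is negligible.
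\end{proof}

\section{Novikov sheaves}
In this section, we describe Novikov sheaves as presheaves on the functions on $X$.

\subsection{Sheaves attached to functions}
For a continuous function $f$ on $X$, let $S_f\subset\Lambda_X$ be the sheaf of locally constant functions $a$ with $v(a)+f>0$. Its stalk at $x$ is $T^{-f(x)}\fm$. Hence $S_f$ is flat, $S_f\otimes S_g=S_{f+g}$, and $S_0$ is the monoidal unit of $\Sh(X,\cA)$. We also have an exact sequence
\begin{equation}\label{eq:MVsheaf}
0\to S_{\min(f,g)}\to S_f\oplus S_g\to S_{\max(f,g)}\to 0.
\end{equation}
For $F\in\Sh(X,\cA)$, we put
\begin{equation}
F(f):=\Hom(S_f,F)=\RG(X,S_{-f}\otimes F).
\end{equation}
Since $X$ is a compact manifold, $F(f)$ commutes with colimits in $F$.

Let $\cP$ be the $\Lambda_0$-linear category whose objects are the continuous functions, with
\[
\hom_\cP(f,g)=T^{\max(f-g)}\Lambda_0\subset\Lambda
\]
and with composition given by multiplication. Then $f\mapsto S_f$ is a functor on $\cP$. If $f\leq g$, then $1\in\hom_\cP(f,g)$, so a $\cP$-module $M$ has restriction maps $M(g)\to M(f)$. If $|f-g|\leq\delta$, then $T^\delta$ is a morphism in both directions. This proves the following.

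\begin{lemma}\label{lem:continuity}
Let $(f_I)$ and $(g_I)$ be increasing families of functions indexed by the subsets $I\subset\{1,\dots,r\}$, with $|f_I-g_I|\leq\delta$. For any $\cP$-module $M$, the total complexes of the cubes $M(f_I)$ and $M(g_I)$ are $2\delta$-isomorphic.
\end{lemma}

Let $\cC$ be a uniformly dense set of functions, and let $\cP_\cC\subset\cP$ be the corresponding full subcategory. The restriction $\aMod(\cP)\to\aMod(\cP_\cC)$ has a fully faithful left adjoint. It is conservative by Lemmas~\ref{lem:nakayama} and~\ref{lem:continuity}. Hence it is an equivalence, and we identify the two categories.

\subsection{Non-conic microsupport}
By the one-dimensional correspondence of \cite{KZ} and the K\"unneth formula of \cite[\S2]{IK}, there is an equivalence $\mu^{\bR}(T^*X)\simeq\Sh(X,\cA)$. It sends $\bigoplus_{c\in\bR}\bK_{\{t\geq f+c\}}$ to $S_f$. We use it to define $\musupp(F)\subset T^*X$ for $F\in\Sh(X,\cA)$.

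Let $\Omega\subset T^*X$ be open. An \emph{$\Omega$-lens} is a pair $f\leq g$ of smooth functions such that, for $0\leq s\leq1$, the part of $\Gamma_{(1-s)f+sg}$ over $\supp(g-f)$ lies in $\Omega$. The next lemma is a form of the criterion in \cite[\S3]{GV}.

\begin{lemma}\label{lem:lens}
A point lies outside $\musupp(F)$ if and only if it has a neighborhood $\Omega$ such that $F(g)\to F(f)$ is an isomorphism for every $\Omega$-lens.
\end{lemma}
\begin{proof}
Let $\cE$ be the equivariant sheaf corresponding to $F$. The map $F(g)\to F(f)$ is an isomorphism exactly when $\RHom(\bK_{\{f\leq t<g\}},\cE)=0$. If $\Omega$ misses $\musupp(F)$, this vanishing follows from the microlocal Morse lemma; see \cite[\S3]{GV}.

Conversely, suppose that it holds for all $\Omega$-lenses, and let $(x,-df(x))\in\Omega$. Let $\varphi\geq0$ run over the $C^1$-small bump functions with small support and $\varphi(x)>0$. The sets $\{f\leq t<f+\varphi\}$ form a basis of neighborhoods of $(x,f(x))$ in $\{t\geq f\}$. Hence the stalk of $\RG_{\{t\geq f\}}\cE$ at this point vanishes. This is the defining condition of the microsupport \cite[\S5.1]{KS}.
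\end{proof}

\subsection{Morita functor}
Consider the functor $\fR\colon\Sh(X,\cA)\to\aMod(\cP)$ given by $\fR F(f)=F(f)$. It preserves colimits. Its left adjoint $\fL$ sends $Y_f$ to $S_f$. We say that a $\cP$-module $M$ is \emph{Mayer--Vietoris} if the square
\[
M(\max(f,g))\to M(f)\oplus M(g)\to M(\min(f,g))
\]
has zero total complex for all $f$ and $g$.

\begin{proposition}\label{prop:descent}
For any $c\in\bR$, the stalks of $\fL M$ are given by
\begin{equation}\label{eq:stalk}
(\fL M)_x\cong\varinjlim_{f(x)>c}M(f).
\end{equation}
The functor $\fR$ is fully faithful, and its image consists of the Mayer--Vietoris modules.
\end{proposition}
\begin{proof}
Multiplication by $T^c$ reduces (\ref{eq:stalk}) to the case $c=0$. The element $1\in(S_f)_x$ then gives a natural map from right to left. Both sides preserve colimits in $M$, and for $M=Y_g$ both are $T^{-g(x)}\fm$. This proves (\ref{eq:stalk}).

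The union of the sheaves $S_{-f}$ with $f(x)>0$ has stalk $\fm$ at $x$ and stalk $\Lambda$ elsewhere. Since $\Lambda$ is negligible, this union is isomorphic in $\Sh(X,\cA)$ to the skyscraper sheaf at $x$. So the counit $(\fL\fR F)_x\to F_x$ is an isomorphism, and $\fR$ is fully faithful. By (\ref{eq:MVsheaf}), each $\fR F$ is Mayer--Vietoris.

Now let $M$ be Mayer--Vietoris. The cone of $M\to\fR\fL M$ is Mayer--Vietoris and is killed by $\fL$. Apply $\fm\otimes(-)/T$ to this cone. We obtain an ordinary $\cP$-module $Q$ with the same two properties, now valid before passing to the quotient. It suffices to show that $Q=0$. Fix $f$. For a closed subset $Z\subset X$, put
\[
Q_f(Z):=\varinjlim_{g>f\text{ on }Z}Q(g).
\]
We check three properties.
\begin{enumerate}
\item $Q_f(\emptyset)=0$. Indeed, the restriction $Q(g)\to Q(g-1)$ is identified with $T$, which is zero on cohomology.
\item $Q_f(Z)$ is the colimit of $Q_f(Z')$ over the closed neighborhoods $Z'$ of $Z$. This is clear.
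\item $Q_f(Z\cup Z')\to Q_f(Z)\oplus Q_f(Z')\to Q_f(Z\cap Z')$ is an exact triangle. Let $g>f$ on $Z$ and $g'>f$ on $Z'$. The functions $\max(g,g')$ are cofinal for $Z\cup Z'$. The functions $\min(g,g')$ are cofinal for $Z\cap Z'$: if $h>f$ on $Z\cap Z'$, the closed sets $Z\cap\{h\leq f\}$ and $Z'\cap\{h\leq f\}$ are disjoint, so we can obtain $g$ and $g'$ by adding to $h$ bump functions with disjoint supports. Now use the Mayer--Vietoris property.
\end{enumerate}
By \cite[Theorem 7.3.4.9]{HTT}, a functor on closed subsets with these properties comes from a sheaf on $X$. The stalks of this sheaf vanish by (\ref{eq:stalk}). As $X$ is a manifold, the sheaf is zero. Hence
\[
0=Q_f(X)=\varinjlim_{\delta\to0}Q(f+\delta)=\fm\otimes Q(f)=Q(f).\qedhere
\]
\end{proof}

\section{Fukaya category}
In this section, we state the input from Floer theory and deduce an excision property.

\subsection{Basics}\label{sec:basics}
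By a \emph{Lagrangian} $L$ we mean a Lagrangian immersion $\tilde L\to T^*X$ of a closed manifold, possibly disconnected, with a grading and a relative spin structure for the background class $\pi^*w_2(X)$. A family of Lagrangians is \emph{in general position} if every finite union of its members has only transverse double points.

Fix a countable family in general position. By Sard's theorem, there is a countable $C^\infty$-dense set $\cC\subset C^\infty(X)$ such that the family stays in general position after we add the graphs $\Gamma_f$ with $f\in\cC$. The graphs carry the grading and relative spin structure of the zero section. We exhaust the enlarged family by finite subfamilies. We also fix a compatible almost complex structure $J$ that is cylindrical at infinity.

To a finite family in general position, \cite[Theorem 1.3 and \S3]{Fuk} associates a unital filtered $A_\infty$-category over $\Lambda_0$. Its objects are the Lagrangians equipped with bounding cochains with coefficients in $\fm$; we call them \emph{branes}. The ambient manifold in \cite{Fuk} is compact. In our case the maximum principle confines all curves to a compact set, so the same construction applies. The gradings make the category $\mathbb{Z}$-graded. We use the model with finite rank morphism spaces \cite[Remark 1.4]{Fuk}.

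Let $\cF_k$ be the category of the $k$-th subfamily. Independence of choices \cite[\S14]{Fuk} gives cohomologically fully faithful functors $\cF_k\to\cF_{k+1}$. As in \cite{FukGH}, we pass to the inductive limit
\[
\cF=\Fuk(T^*X):=\varinjlim_k\cF_k .
\]
Any computation involving finitely many branes is done in one sufficiently large $\cF_k$. We denote a brane and its Lagrangian by the same letter, write $\hom=CF$, and give each $\Gamma_f$ the zero bounding cochain.

By Stokes' theorem, we may fix the sign of the symplectic form so that a polygon on $\Gamma_{f_0},\dots,\Gamma_{f_j}$ with inputs $x_1,\dots,x_j$ and output $y$ has area
\begin{equation}\label{eq:area}
(f_j-f_0)(y)-\sum_{i=1}^j(f_i-f_{i-1})(x_i).
\end{equation}
We use the following properties.

\begin{description}
\item[(F1) Finiteness.] Each $\hom(L,L')$ is a finite free complex. If the two Lagrangians are different, it has basis $L\cap L'$. If they are the same, it has a basis consisting of a basis of $H^*(\tilde L;\bK)$ and two generators for each double point.

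\item[(F2) Graphs.] We have $\hom(\Gamma_f,\Gamma_f)=H^*(X;\Lambda_0)$. For $f\neq g$, the degree of a generator $x$ of $\hom(\Gamma_f,\Gamma_g)$ is its Morse index as a critical point of $g-f$. In the rescaled bases $T^{(g-f)(x)}x$, all structure constants among graphs lie in $\bK$, including those of the functors $\cF_k\to\cF_{k+1}$. Any two graphs are isomorphic over $\Lambda$.

\item[(F3) Support.] For each brane $L$ there is $\varepsilon_L>0$, independent of $k$, with the following property. Let $\Gamma_{f_0},\dots,\Gamma_{f_j}$ be distinct graphs different from $L$, with $j\geq0$. Let $p\in\Gamma_{f_j}\cap L$, $q\in\Gamma_{f_0}\cap L$ and $x_i\in\Gamma_{f_{i-1}}\cap\Gamma_{f_i}$. Suppose that $T^aq$ occurs in $m_{j+1}(p,x_j,\dots,x_1)$ with $a<\varepsilon_L$. Then there is a possibly broken $J$-holomorphic polygon of area $a$ with these corners, whose side on $L$ lifts to a path in $\tilde L$.

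\item[(F4) Energy zero.] (a) For every brane $L$ and every $f\in\cC$, the pairing
\[
\hom(L,\Gamma_f)\otimes\hom(\Gamma_f,L)\xrightarrow{m_2}\hom(\Gamma_f,\Gamma_f)\to H^n(X;\Lambda_0)[-n]
\]
is perfect. (b) In the algebra $\hom(L,L)\otimes\bK$, the space $H^{>0}(\tilde L;\bK)$ and the double points span a nilpotent ideal. An element of $H^0(\tilde L;\bK)$ acts on a generator $p\in\Gamma_f\cap L$ of $\hom(\Gamma_f,L)\otimes\bK$ by its value at $p$.
\end{description}

These properties are built into the construction. Property (F2) follows from (\ref{eq:area}), the absence of discs on graphs, and Hamiltonian invariance \cite[\S15]{Fuk}. Property (F3) expresses that an empty moduli space contributes nothing. One takes $\varepsilon_L$ smaller than the valuation of the bounding cochain and than the area of every non-constant polygon with boundary on $L$ alone. This bound is preserved by $\cF_k\to\cF_{k+1}$, since these functors are defined by the same moduli spaces. Property (F4) can be checked modulo $\fm$, where only constant polygons contribute. They give the cup product and the identity $m_2(p^\vee,p)=\pm[\mathrm{pt}]$, where $p$ and $p^\vee$ are the two generators attached to a transverse intersection point \cite{AJ}. For embedded Lagrangians, (F4a) is also part of the cyclic structure in \cite{AFOOO}.

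\subsection{Continuation elements}
By (F2), the rescaled generators span an $A_\infty$-category over $\bK$. Its objects are all isomorphic, with one-dimensional $H^0$. Choosing an isomorphism from one fixed graph to each of the others, we obtain nonzero classes $c_{fg}$ of degree zero with $c_{gh}c_{fg}=c_{fh}$ and $c_{ff}=1$. There are no generators of negative degree, so each class has a unique representative. For $f\neq g$ it has the form
\begin{equation}\label{eq:cont}
c_{fg}=\sum_x\kappa_xT^{(g-f)(x)}x,\qquad\kappa_x\in\bK,
\end{equation}
where $x$ runs over the local minima of $g-f$.

If $s\geq\max(f-g)$, then $T^sc_{fg}$ is defined over $\Lambda_0$. Thus $T^s\mapsto T^sc_{fg}$ is a $\Lambda_0$-linear functor $\cP_\cC\to H^0(\cF)$. The morphism complexes between graphs have no negative cohomology, so this functor lifts canonically to
\[
\iota\colon\cP_\cC\to\cF,\qquad f\mapsto\Gamma_f.
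\]
For a brane $L$, we put $M_L:=\iota^*Y_L\in\aMod(\cP)$. For $f\in\cC$, we have $M_L(f)=\hom(\Gamma_f,L)$.

\subsection{Locality}
Let $L$ be a brane and let $B\subset\tilde L$ be a closed ball avoiding the double points. Let $O$ be a compact neighborhood of $\partial B$ in $T^*X$. We call a smooth function $f$ \emph{admissible} if $\Gamma_f\cap O=\emptyset$. Choose a primitive $\ell$ of $-\xi\,dx$ on $B$. If $\Gamma_f$ meets $B$ in a single point $z_f$, we put
\[
a(f):=\ell(z_f)-f(\pi(z_f)).
\]

\begin{lemma}\label{lem:local}
There is $\varepsilon>0$, depending only on $L$, $B$ and $O$, such that the following hold modulo $T^\varepsilon$.
\begin{enumerate}
\item For distinct admissible $f_0,\dots,f_j\in\cC$, the maps $m_{j+1}(-,x_j,\dots,x_1)$ from $\hom(\Gamma_{f_j},L)$ to $\hom(\Gamma_{f_0},L)$ preserve the decomposition into generators in $B$ and generators outside $B$.
\item Let $f<g$ be in $\cC$. Suppose that every function on the segment from $f$ to $g$ is admissible and that its graph meets $B$ transversally in exactly one point. Then
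\[
m_2(z_g,c_{fg})=\kappa\,T^{a(f)-a(g)}z_f\qquad\text{with }\kappa\in\bK^\times.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a small $r>0$ such that $O$ contains the ball of radius $r$ about each point of $\partial B$. Consider a polygon as in (F3) whose side on $L$ passes through a point $y\in\partial B$. A non-constant component passes through $y$, and its boundary inside the $r$-ball about $y$ lies on $L$. By the monotonicity lemma \cite[Proposition 4.7.2]{Sik}, its area is at least $Cr^2$, where $C>0$ depends only on $J$ and $L$. Put $\varepsilon=\min(\varepsilon_L,Cr^2)$. Then no polygon contributing modulo $T^\varepsilon$ has its side on $L$ meeting $\partial B$. This proves (1).

We prove (2). Let $f,g\in\cC$ be any admissible functions whose graphs each meet $B$ in one point. The $B$-part of $\hom(\Gamma_f,L)/T^\varepsilon$ has rank one and hence zero differential. So it is a direct summand of the cohomology, and the morphisms $T^sc_{fg}$ act functorially on these summands. If the side of a polygon on $L$ stays in $B$, its area is given by (\ref{eq:area}), with $\ell$ as the last function. Together with (\ref{eq:cont}), this shows that $T^sc_{fg}$ acts by an element of $\bK\cdot T^{s+a(f)-a(g)}$.

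Suppose that $|f-g|\leq\eta<\varepsilon/2$. The composite of $T^\eta c_{fg}$ and $T^\eta c_{gf}$ is $T^{2\eta}$, which is nonzero modulo $T^\varepsilon$. So the coefficient in $\bK$ is nonzero. This proves (2) for nearby functions. In general, divide the segment into short steps and replace the interior division points by $C^2$-close elements of $\cC$. We obtain a strictly increasing chain from $f$ to $g$. Along it the coefficients multiply, and the exponents add up to $a(f)-a(g)$.
\end{proof}

\subsection{Excision}
\begin{proposition}\label{prop:excision}
Let $r\in\{1,2\}$. Let $f$ and $\varphi_1,\dots,\varphi_r$ be smooth functions with $\varphi_i\geq0$, and put $f_I=f+\sum_{i\in I}\varphi_i$. Suppose that, for every $I$, no point of $\Gamma_{f_I}\cap L$ lies over $\bigcap_{i=1}^r\supp(\varphi_i)$. Then the total complex of the cube $M_L(f_I)$ is zero.
\end{proposition}
\begin{proof}
The hypothesis is open in $f$. By Lemmas~\ref{lem:nakayama} and~\ref{lem:continuity}, we may therefore assume that each $\Gamma_{f_I}$ is transverse to $L$ and avoids its double points. Let $Z$ be the finite set $\bigcup_I(\Gamma_{f_I}\cap L)$. For each $z\in Z$, choose an index $j(z)$, a ball $B_z\subset\tilde L$ about $z$, and a compact neighborhood $O_z$ of $\partial B_z$ such that
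\begin{itemize}
\item the balls are pairwise disjoint;
\item $\pi(B_z\cup O_z)$ is disjoint from $\supp(\varphi_{j(z)})$;
\item each $\Gamma_{f_I}$ misses $O_z$ and meets $B_z$ at most in $z$.
\end{itemize}
Let $\varepsilon$ be the minimum of the constants of Lemma~\ref{lem:local} for these balls.

For small $\delta>0$, choose $g_I\in\cC$ within $C^2$-distance $\delta/3$ of $f_I+|I|\delta$. Then $g_I<g_{I'}$ whenever $I\subsetneq I'$. The graphs $\Gamma_{g_I}$, with the continuation elements along the edges of the cube and the usual signs, form a twisted complex $K$. Indeed, the quadratic terms of the Maurer--Cartan equation cancel and there are no others. Since the mapping spaces between graphs are discrete, $K$ is the total cofiber of the cube $\iota(g_I)$. So $\hom(K,L)$ is, up to shift, the total complex of $M_L(g_I)$.

By Lemma~\ref{lem:local}(1), the complex $\hom(K,L)/T^\varepsilon$ is a direct sum of blocks indexed by $z\in Z$. Fix $z$ and put $j=j(z)$. Filter the block of $z$ by $|I\setminus\{j\}|$. The graded pieces are sums of cones of the $B_z$-components of the maps
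\[
\hom(\Gamma_{g_{I\cup\{j\}}},L)\to\hom(\Gamma_{g_I},L),\qquad j\notin I.
\]
Near $\pi(B_z\cup O_z)$ we have $f_{I\cup\{j\}}=f_I$. If $z\notin\Gamma_{f_I}$, both components are zero. If $z\in\Gamma_{f_I}$, Lemma~\ref{lem:local}(2) shows that the map is a unit times $T^a$ with $a=O(\delta)$. In either case the cone is $O(\delta)$-small.

Thus $\hom(K,L)/T^\varepsilon$ is $O(\delta)$-small, and $\varepsilon$ does not depend on $\delta$. The proposition follows from Lemmas~\ref{lem:continuity} and~\ref{lem:nakayama}.
\end{proof}

\begin{corollary}\label{cor:MV}
For every brane $L$, the module $M_L$ is Mayer--Vietoris.
\end{corollary}
\begin{proof}
Let $f,g$ be continuous and put $h=\min(f,g)$. The functions $f-h$ and $g-h$ are non-negative and their product is zero. So they are uniform limits of non-negative smooth functions $\varphi_1,\varphi_2$ with disjoint supports. Approximate $h$ by smooth functions as well. Now apply Proposition~\ref{prop:excision} with $r=2$, followed by Lemmas~\ref{lem:continuity} and~\ref{lem:nakayama}.
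\end{proof}

\section{Family Floer functor}
In this section, we construct $\Phi$ and prove Theorem~\ref{thm:main}.

\subsection{Definition}
The restriction $\iota^*\colon\aMod(\cF)\to\aMod(\cP)$ preserves colimits, and Mayer--Vietoris modules are closed under shifts and colimits. By Corollary~\ref{cor:MV} and Proposition~\ref{prop:descent}, we have $\iota^*\cong\fR\circ\Phi$, where
\[
\Phi:=\fL\circ\iota^*\colon\aMod(\cF)\to\Sh(X,\cA).
\]
We write $\Phi(L)$ for $\Phi(Y_L)$. By construction, $\Hom(S_f,\Phi(L))=\hom(\Gamma_f,L)$ for $f\in\cC$. By (\ref{eq:stalk}), the stalk $\Phi(L)_x$ is the colimit of these Floer complexes as $\Gamma_f$ degenerates to the cotangent fiber at $x$. In this sense $\Phi$ is the family Floer functor.

The functor $\Phi$ preserves colimits. It has the left adjoint $\Psi:=\iota_!\circ\fR$, where $\iota_!$ is the left adjoint of $\iota^*$. We have $\Psi(S_f)=Y_{\Gamma_f}$ for $f\in\cC$.

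\subsection{Graphs}
\begin{lemma}\label{lem:graphs}
For $h\in\cC$, the unit $S_h\to\Phi\Psi(S_h)=\Phi(\Gamma_h)$ is an isomorphism. Consequently, $\Psi$ is fully faithful.
\end{lemma}
\begin{proof}
The unit is obtained by applying $\fL$ to the natural map $u\colon Y_h\to M_{\Gamma_h}$. We compute its stalk at $x\in X$.

Choose a Morse function $\psi$ whose only local maximum is at $x$, with $\psi(x)=0$. Its other critical values lie in an interval $[-D,-\gamma]$ with $\gamma>0$. Choose $f_j\in\cC$ very close in $C^2$ to $h+j\psi+2^{-j}$. The sequence $(f_j)$ is decreasing, and it is cofinal among the functions $f$ with $f(x)>h(x)$. By (\ref{eq:stalk}), it suffices to show that the colimit of the cones $Q_j$ of $u(f_j)$ is negligible.

The function $h-f_j$ has a unique local minimum. So the degree zero part of $\hom(\Gamma_{f_j},\Gamma_h)$ has rank one. By (\ref{eq:cont}), it is generated by $T^{\max(f_j-h)}c_{f_jh}$. Thus $u(f_j)$ is the inclusion of this part, and $Q_j$ is the quotient complex spanned by the other critical points. The values of $h-f_j$ at these points lie in $[j\gamma-1,jD+1]$.

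By (F2), the coefficient of $q$ in the image of $p$ under $Q_j\to Q_{j'}$ belongs to
\[
\bK\cdot T^{(h-f_{j'})(q)-(h-f_j)(p)}.
\]
For $j'\gg j$ the exponent exceeds $1$. Hence $\varinjlim Q_j/T=0$, which proves the first claim. The second follows because $\Phi\Psi$ preserves colimits and the sheaves $S_h$ generate $\Sh(X,\cA)$.
\end{proof}

\subsection{Sheaf quantizations}
\begin{proposition}\label{prop:musupp}
Let $L$ be a brane and put $F=\Phi(L)$. Then $\musupp(F)=L$.

Moreover, let $\Gamma_f$ be a graph in the family different from $L$, and let $z\in\Gamma_f\cap L$. Let $\varphi\colon X\to[0,1]$ be smooth and equal to $1$ near $\pi(z)$, and suppose that no other point of $\Gamma_f\cap L$ lies over $\supp(\varphi)$. Then, for all sufficiently small $c>0$, the cone of $F(f+c\varphi)\to F(f)$ is $\delta$-isomorphic to a shift of $\Lambda_0/T^c$ for every $\delta>0$.
\end{proposition}
\begin{proof}
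The inclusion $\musupp(F)\subset L$ follows from Lemma~\ref{lem:lens} and the case $r=1$ of Proposition~\ref{prop:excision}.

We prove the second assertion. For small $c$, we have $\Gamma_{f+c\varphi}\cap L=\Gamma_f\cap L$. Choose small balls $B_w$ about the points $w$ of this set, and neighborhoods $O_w$ of their boundaries, so that $\varphi$ is constant near each $\pi(B_w\cup O_w)$. Lemma~\ref{lem:local} gives a constant $\varepsilon$ independent of $c$. We take $c<\varepsilon/2$.

Let $g\in\cC$ be within $C^2$-distance $\delta/3$ of $f+c\varphi+\delta$. Consider the perfect complex
\[
P=\Cone\bigl(\hom(\Gamma_g,L)\to\hom(\Gamma_f,L)\bigr).
\]
By Lemma~\ref{lem:local}, $P/T^\varepsilon$ is the direct sum of shifted cones of $T^{a_w}$ on $\Lambda_0/T^\varepsilon$. Here $a_z=c+O(\delta)$, and $a_w=O(\delta)$ for $w\neq z$. A perfect complex over $\Lambda_0$ is a sum of shifts of modules $\Lambda_0$ and $\Lambda_0/T^a$. Comparing reductions, we see that $P$ is a sum of shifts of the modules $\Lambda_0/T^{a_w}$. The assertion now follows from Lemma~\ref{lem:continuity}.

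The points $z$ of this kind are dense in $L$. For any neighborhood $\Omega$ of $z$, we can choose $\varphi$ and $c$ so that $(f,f+c\varphi)$ is an $\Omega$-lens. The cone just computed is nonzero. By Lemma~\ref{lem:lens}, we obtain $L\subset\musupp(F)$.
\end{proof}

\subsection{Finiteness}\label{sec:finite}
Fix a brane $L$ and put $F=\Phi(L)$. Choose $N$ such that $L\subset\{|\xi|<N-1\}$. In this subsection, $\rho>0$ is less than a quarter of the injectivity radius, and $d_y:=d(y,-)$.

\begin{lemma}\label{lem:ball}
For every $y\in X$, the restriction $\RG(\overline B(y,\rho),S_{Nd_y}\otimes F)\to F_y$ is an isomorphism.
\end{lemma}
\begin{proof}
For integers $j\geq\max(N,3)$, define functions of $r\geq0$ by
\[
\sigma'_j(r)=j\min(r,3\rho),\qquad
\sigma_j(r)=\min\bigl(\sigma'_j(r),\,Nr+j^2\max(r-\rho,0)\bigr).
\]
They agree at $0$ and on $[2\rho,\infty)$. Both have slope at least $N$ on $[0,3\rho]$ and are constant afterwards. Hence they can be uniformly approximated by smooth functions $\tau\leq\tau'$ with the following properties: both are constant near $0$ and on $[7\rho/2,\infty)$, and both have slope greater than $N-1$ on $\supp(\tau'-\tau)$.

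The functions $-\tau'(d_y)\leq-\tau(d_y)$ are smooth, and their graphs miss $L$ over the support of their difference. By Proposition~\ref{prop:excision} and Lemmas~\ref{lem:continuity} and~\ref{lem:nakayama}, the map
\[
\RG(X,S_{\sigma_j(d_y)}\otimes F)\to\RG(X,S_{\sigma'_j(d_y)}\otimes F)
\]
is an isomorphism.

Now take the colimit over $j$. The union of the sheaves $S_{\sigma_j(d_y)}$ agrees with $S_{Nd_y}$ on $\overline B(y,\rho)$ and with $\Lambda_X$ outside it. The union of the sheaves $S_{\sigma'_j(d_y)}$ has stalk $\fm$ at $y$ and stalk $\Lambda$ elsewhere. Since $\Lambda$ is negligible, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:approx}
For $x\in X$ and $\delta>0$, there is a neighborhood $U$ of $x$ such that
\begin{enumerate}
\item $T^\delta\id_{F|_U}$ factors through the constant sheaf $(F_x)_U$;
\item $T^\delta\id_{(F/T)|_U}$ factors through a constant sheaf $P_U$, with $P$ a perfect complex.
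\end{enumerate}
\end{lemma}
\begin{proof}
For a continuous function $k$ on $X\times X$ and a closed subset $Z\subset X\times X$, put
\[
[k,Z]:=\mathrm{R}p_{1*}\bigl((S_k)_Z\otimes p_2^{-1}F\bigr).
\]
Let $\Delta$ be the diagonal and let $W=\{d\leq\rho\}$. By proper base change and Lemma~\ref{lem:ball}, the restriction $[Nd,W]\to[Nd,\Delta]=F$ is an isomorphism. On $W$ we have $T^{N\rho}S_{Nd}\subset S_0$. Hence $T^{N\rho}\id_F$ factors as
\[
F\cong[Nd,W]\xrightarrow{T^{N\rho}}[0,W]\to[0,\Delta]=F.
\]

Put $U=B(x,\rho/4)$, $B'=\overline B(x,\rho/4)$ and $B=\overline B(x,\rho/2)$. Over $U$, we have $\Delta\subset U\times B'\subset U\times B\subset W$. So $T^{N\rho}\id_{F|_U}$ factors through the map of constant sheaves $V_U\to V'_U$, where $V=\RG(B,F)$ and $V'=\RG(B',F)$.

On $B'$ we have $T^{N\rho}S_{Nd_x}\subset S_0\subset S_{Nd_x}$. By Lemma~\ref{lem:ball}, applied with radius $\rho/4$, the objects $V'$ and $F_x$ are $N\rho$-isomorphic. This proves (1) once $2N\rho\leq\delta$.

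For (2), choose a continuous $h\colon X\to[0,1]$ equal to $1$ on $B'$ and to $0$ outside $B$. The restriction $(S_0/S_{-1})_B\to(S_0/S_{-1})_{B'}$ factors through $S_0/S_{-h}$. Hence $V/T\to V'/T$ factors through
\[
\RG(X,(S_0/S_{-h})\otimes F)=\Cone(F(h)\to F(0)).
\]
Approximate the pair $0\leq h$ by an increasing pair in $\cC$. By Lemma~\ref{lem:continuity} and (F1), this cone is $N\rho$-isomorphic to a perfect complex. This proves (2).
\end{proof}

\begin{proposition}\label{prop:atomic}
The functor $\Hom(F,-)\colon\Sh(X,\cA)\to\cA$ preserves direct sums.
\end{proposition}
\begin{proof}
Fix a family $(G_i)$ of objects. For a sheaf $G$ on an open subset of $X$, let $Q(G)$ be the cone of
\[
\bigoplus_i\cHom(G,G_i)\to\cHom\Bigl(G,\bigoplus_iG_i\Bigr).
\]
The functor $Q$ is exact and $\Lambda_0$-linear, and it commutes with restriction to open subsets. It vanishes on constant sheaves with perfect values. By Lemma~\ref{lem:approx}(2), each stalk of $Q(F/T)\cong(Q(F)/T)[-1]$ is $\delta$-small for every $\delta>0$. So $Q(F)=0$ by Lemma~\ref{lem:nakayama}. Finally, $\RG(X,-)$ preserves direct sums.
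\end{proof}

\subsection{Equivalence}\label{sec:proof}
\begin{theorem}\label{thm:equiv}
The functor $\Phi\colon\aMod(\cF)\to\Sh(X,\cA)$ is an equivalence.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:graphs}, $\Psi$ is fully faithful. Both $\Phi$ and $\Psi$ preserve colimits, so it remains to show that the counit is an isomorphism on representable modules. Fix a brane $L$, put $F=\Phi(L)$, and consider the triangle
\begin{equation}\label{eq:triangle}
\Psi(F)\to Y_L\to C\to\Psi(F)[1].
\end{equation}
We must prove that $C=0$. Since $\Psi$ is fully faithful, we have $\Phi(C)=0$. In other words,
\begin{equation}\label{eq:orth}
C(\Gamma_f)=0\qquad\text{for all }f\in\cC.
\end{equation}

\subsection*{Step 1}
We show that $\Hom(C,Y_{\Gamma_f})=0$ for all $f\in\cC$. For any $M\in\aMod(\cF)$, evaluation at $\Gamma_f$ and projection to the top degree give a natural map
\[
\Hom(M,Y_{\Gamma_f})\to\Hom\bigl(M(\Gamma_f),\hom(\Gamma_f,\Gamma_f)\bigr)\to\Hom\bigl(M(\Gamma_f),\Lambda_0[-n]\bigr).
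\]
By (F4a), the composite is an isomorphism when $M$ is representable. Both ends send colimits in $M$ to limits, so it is an isomorphism for every $M$. Now take $M=C$ and use (\ref{eq:orth}).

\subsection*{Step 2}
We show that the triangle (\ref{eq:triangle}) splits. For $G\in\Sh(X,\cA)$, there is an exact triangle
\[
\Hom(C,\Psi(G))\to\Psi(G)(L)\to\Hom(F,G)\to.
\]
The second term preserves direct sums in $G$. So does the third, by Proposition~\ref{prop:atomic}. Hence the objects $G$ with $\Hom(C,\Psi(G))=0$ are closed under shifts and colimits. By Step 1, they include the generators $S_f$. Therefore $\Hom(C,\Psi(G))=0$ for every $G$.

In particular, the last arrow of (\ref{eq:triangle}) is zero, and $Y_L\cong\Psi(F)\oplus C$. Let $e$ be the idempotent endomorphism of $Y_L$ that projects onto $C$. By (\ref{eq:orth}), it acts by zero on $\hom(\Gamma_f,L)$ in $\cA$ for every $f\in\cC$.

\subsection*{Step 3}
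We show that $C=0$ by reducing $e$ modulo $\fm$. Choose finitely many graphs $\Gamma_f$ in the family, different from $L$, which together meet every component of $\tilde L$. The complexes $\hom(L,L)$ and $\hom(\Gamma_f,L)$ are perfect. So there is $\varepsilon>0$ such that they have finite free models whose differentials are divisible by $T^\varepsilon$. Then
\[
A:=H^0(\hom(L,L)/T^\varepsilon)
\]
is a finite free $\Lambda_0/T^\varepsilon$-algebra, with $A/\fm A=H^0(\hom(L,L)\otimes\bK)$. Similarly, $H^*(\hom(\Gamma_f,L)/T^\varepsilon)$ is free over $\Lambda_0/T^\varepsilon$, with reduction $H^*(\hom(\Gamma_f,L)\otimes\bK)$.

The endomorphism $e$ is a morphism $\fm\to\hom(L,L)$ in the derived category of $\Lambda_0$. It therefore induces an idempotent $e_\varepsilon$ in the algebra
\[
A':=\mathrm{Hom}_{\Lambda_0}(\fm,A)=\varprojlim_{\varepsilon'<\varepsilon}A/T^{\varepsilon'}A.
\]
Every element of the kernel of $A'\to A/\fm A$ is divisible by a positive power of $T$, and is thus nilpotent.

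Let $\bar e\in A/\fm A$ be the image of $e_\varepsilon$. By Step 2, it acts by zero on $H^*(\hom(\Gamma_f,L)\otimes\bK)$ for each of the chosen graphs. By (F4b), its component in $H^0(\tilde L;\bK)$ vanishes, and so $\bar e$ is nilpotent. Hence $e_\varepsilon$ is a nilpotent idempotent, that is, $e_\varepsilon=0$.

It follows that, for every brane $L'$, the idempotent $e$ acts by zero on the almost module $H^*(\hom(L',L)/T^\varepsilon)$. Its image there is $H^*(C(L')/T^\varepsilon)$. Thus $C(L')$ is negligible for every $L'$, and $C=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) follows from the definition of $\Phi$ and Lemma~\ref{lem:graphs}. Part (2) is Proposition~\ref{prop:musupp}, and part (4) is Theorem~\ref{thm:equiv}. Part (3) follows from (4), since the Yoneda functor is almost fully faithful by (F1).
\end{proof}

\section{Application: Lagrangians over the Novikov field}
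In this section, we invert $T$ and prove Corollary~\ref{cor:field}.

\subsection{Local systems}
\begin{lemma}\label{lem:perfect}
Let $V\in\cA$. Suppose that $T^{1/8}\id_{V/T}$ factors through a perfect complex. Then $T^c\id_V$ factors through a perfect complex for some $c>0$.
\end{lemma}
\begin{proof}
Put $H=H^*(V_*)$. By hypothesis, $T^{3/8}H^*(V_*/T)$ is contained in a finitely generated module. Hence so is its submodule $T^{3/8}(H/TH)$.

A submodule $M$ of a finitely generated $\Lambda_0$-module is a quotient of a finite extension of ideals. Every nonzero ideal $I$ satisfies $T^\eta I\subset(a)\subset I$ for a suitable $a$, however small $\eta>0$ is. So $M$ has a finitely generated submodule containing $T^{1/8}M$. We conclude that $T^{1/2}H\subset H_0+TH$ for some finitely generated graded submodule $H_0\subset H$.

In each degree, the module $H'=T^{1/2}(H/H_0)$ is derived complete and satisfies $H'=T^{1/2}H'$. By the derived Nakayama lemma, $H'=0$. Thus $T^{1/2}H\subset H_0$.

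Now $H_0$ is the sum of a finite free module $P$ and a module killed by a power of $T$. The inclusion of $P$ lifts to a morphism $P\to V_*$, and the cohomology of its cone is killed by some $T^a$. Every ideal of $\Lambda_0$ is flat and countably generated, so $\Lambda_0$ has global dimension at most $2$. Hence a composite of three morphisms that vanish on cohomology is zero \cite{Chr}. So the cone is $3a$-small, and $T^{3a}\id_V$ factors through $P$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:field}(1)]
For a brane $L$ with $F=\Phi(L)$, put $E_L:=F_*\otimes\Lambda$. By Lemmas~\ref{lem:approx} and~\ref{lem:perfect}, each point has a neighborhood $U$ on which some $T^c\id_F$ factors through a constant sheaf $P_U$ with $P$ perfect. The map $P_U\to(P_U)_*$ has a cone that is $\delta$-small for every $\delta>0$. After increasing $c$, we therefore have such a factorization for $F_*$ itself. So $E_L$ is locally a retract of $(P\otimes\Lambda)_U$. Its cohomology sheaves are thus locally constant of finite rank, and only finitely many are nonzero.

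For a second brane $L'$ with $F'=\Phi(L')$, consider the map
\[
\cHom_{\Lambda_0}(F_*,F'_*)\otimes\Lambda\to\cHom_\Lambda(E_L,E_{L'}).
\]
Locally, it is a retract of the corresponding map for constant sheaves with perfect values. So it is an isomorphism. The functor $\RG(X,-)$ commutes with $-\otimes\Lambda$. By Theorem~\ref{thm:main}(3), we obtain
\[
\hom(L,L')\otimes\Lambda\cong\RHom(F_*,F'_*)\otimes\Lambda\cong\RHom(E_L,E_{L'}).\qedhere
\]
\end{proof}

\subsection{Embedded Lagrangians}
\begin{proof}[Proof of Corollary~\ref{cor:field}(2)]
We follow the degree argument of \cite{FSS}. By (F1), $\hom(L,L)$ is a complex on $H^*(L;\Lambda_0)$. It has nothing in negative degrees, and its degree zero part is spanned by the unit. Hence $\RHom(E_L,E_L)$ has no negative cohomology, and its $H^0$ is $\Lambda$. In particular, $E_L\neq0$.

Since $X$ is simply connected, the cohomology sheaves of $E_L$ are constant. Let $a$ and $b$ be the lowest and highest degrees in which they are nonzero. Then
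\[
H^{a-b}\RHom(E_L,E_L)=\mathrm{Hom}(H^b(E_L),H^a(E_L))\neq0,
\]
so $a=b$. Since $H^0\RHom(E_L,E_L)$ is one-dimensional, $E_L$ has rank one. Thus $E_L\cong\Lambda_X[-a]=E_{\Gamma_f}[-a]$. By part (1), $L$ is isomorphic to $\Gamma_f[-a]$ over $\Lambda$.

It follows that $HF^i(L,L;\Lambda)\cong H^i(X;\Lambda)$, which gives $b_i(L)\geq b_i(X)$. Finally, suppose that two such Lagrangians were disjoint. They would be in general position, so both would belong to one category $\Fuk(T^*X)$. Their Floer cohomology would be both zero and a shift of $H^*(X;\Lambda)$, which is impossible.
\end{proof}

\end{document}
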